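\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}

\title{Ramsey numbers of sparse hypergraphs in two colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $k\ge3$ every $k$-uniform hypergraph $H$ with $n$ vertices and maximum degree $\Delta$ has two-colour Ramsey number at most $t_k(c\sqrt{\Delta})\,n$, where $t_k$ is a tower of height $k$ and $c$ depends only on $k$. The best previous bound had $\Delta$ in place of $\sqrt\Delta$, which is sharp for four colours. Our result answers a question of Conlon, Fox and Sudakov in the negative. With three colours we lose only a factor $\log\Delta$ at the top of the tower. We also show that $r(H)\le t_k(cm^{1/3})$ if $H$ has $m$ edges and no isolated vertices. For every $k$, both two-colour bounds are best possible up to the value of $c$, provided that the Ramsey numbers of complete $3$-uniform hypergraphs are doubly exponential, as conjectured by Erd\H{o}s, Hajnal and Rado.
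\end{abstract}

\section{Introduction}

Let $H$ be a $k$-uniform hypergraph, or $k$-graph. Its \emph{Ramsey number} $r(H;q)$ is the least $N$ such that every $q$-colouring of the edges of the complete $k$-graph $K_N^{(k)}$ contains a monochromatic copy of $H$. We write $r(H)=r(H;2)$. These numbers are measured by the tower functions $t_1(x)=x$ and $t_{i+1}(x)=2^{t_i(x)}$. Erd\H{o}s and Rado \cite{ER} proved that $r(K_s^{(k)};q)\le t_k(cs)$, and the stepping-up construction of Erd\H{o}s and Hajnal (see \cite{GRS}) matches this when $q\ge4$. For two colours the known lower bound is one exponential smaller. Erd\H{o}s, Hajnal and Rado \cite{EHR} conjectured that $r(K_s^{(3)})\ge 2^{2^{cs}}$ for some $c>0$, and this is still open.

Sparse graphs have far smaller Ramsey numbers than cliques. Chv\'atal, R\"odl, Szemer\'edi and Trotter \cite{CRST} showed that $r(H)\le c(\Delta)n$ for every graph with $n$ vertices and maximum degree $\Delta$. Graham, R\"odl and Ruci\'nski \cite{GRR} showed that $c(\Delta)$ must be at least exponential in $\Delta$, and Dragani\'c and Sudakov \cite{DS} recently proved an exponential upper bound.

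For hypergraphs, an almost linear bound of Kostochka and R\"odl \cite{KR} was followed by linear bounds obtained from the hypergraph regularity method \cite{CFKO,NORS}. Conlon, Fox and Sudakov \cite{CFS} then used dependent random choice to prove that
\begin{equation}\label{old}
r(H;q)\le t_k(c\Delta)\,n
\end{equation}
for every $k$-graph with $n$ vertices and maximum degree $\Delta$, where $k\ge4$ and $c=c(k,q)$. For $k=3$ their bound had an extra factor $\log\Delta$ at the top, which was removed in \cite{DS}. Brada\v{c}, Hunter and Sudakov \cite{BHS} showed that (\ref{old}) is sharp for $q\ge4$. Problem 2 of \cite{CFS} asks whether it is also sharp for two colours. The best lower bound in that case is $t_{k-1}(c\Delta\log\log\Delta)n$, due to Fan and Lin \cite{FL}.

We show that the answer is negative for every $k\ge3$. The proof allows a few vertices of large degree. Call $H$ \emph{$\Delta$-bounded} if all of its vertices have degree at most $\Delta$, apart from a set $W$ of at most $\sqrt\Delta$ \emph{exceptional} vertices.

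\begin{theorem}\label{main}
For every $k\ge3$ there is a constant $c$ such that every $\Delta$-bounded $k$-graph $H$ on $n$ vertices satisfies
\[r(H)\le t_k(c\sqrt\Delta)\,n.\]
\end{theorem}

Thus the dependence on $\Delta$ changes with the number of colours. A dependence on the number of colours was first observed, for a different family of hypergraphs, by Conlon, Fox and R\"odl \cite{CFR}. In our problem the change occurs between three and four colours.

\begin{theorem}\label{three}
For every $k\ge3$ there is a constant $c$ such that, for $\Delta\ge2$, every $\Delta$-bounded $k$-graph $H$ on $n$ vertices satisfies $r(H;3)\le t_k(c\sqrt\Delta\log\Delta)\,n$.
\end{theorem}

Conlon, Fox and Sudakov also asked whether $r(H)\le t_k(cm^{1/k})$ for $k$-graphs with $m$ edges and no isolated vertices. The best known bound was $t_k(c\sqrt m)$, which is sharp for four colours \cite{CFS,BFS}. Such a hypergraph is $\lceil(km)^{2/3}\rceil$-bounded and has at most $km$ vertices. Theorem \ref{main} therefore gives the following, which answers their question affirmatively for $k=3$.

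\begin{corollary}\label{edges}
For $k\ge 3$, every $k$-graph $H$ with $m$ edges and no isolated vertices satisfies $r(H)\le t_k(cm^{1/3})$, where $c$ depends only on $k$.
\end{corollary}

Applied to $K_s^{(3)}$, both two-colour results give the Erd\H{o}s--Rado bound $2^{2^{O(s)}}$. In Section 5 we show that, for every $k\ge3$, they are sharp up to the constant if the conjecture of Erd\H{o}s, Hajnal and Rado is true.

The main case of the proof is $k=3$. We distribute the vertices of $H$ among $O(\sqrt\Delta)$ ordered parts, so that no edge lies inside a part and each vertex forms an edge with few pairs that do. Triples with two vertices in one part are of two kinds, according to whether the third vertex lies in an earlier or a later part. The four-colour constructions work by giving the two kinds disjoint sets of colours. In Section 3 we build arrays in which a vertex can be used either with its row or with its column, and the two uses give \emph{different} colours to triples of the second kind. With two colours, one of these is the colour we need. Section 2 contains the embedding lemmas, which build on the method of \cite{DS}, and Section 4 completes the proofs.

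Throughout, colourings have at most three colours, logarithms are to base $2$, and $\Delta$ is a sufficiently large integer. The last assumption only affects the constants.

\section{Two embedding lemmas}

We use the following device for looking ahead in a greedy embedding. It is a form of an argument from \cite{Con,FS,CFS}.

\begin{lemma}\label{safe}
Let $\rho>0$ and let $\mathcal D$ be a finite family of sequences from a finite set, with $\sum_{S\in\mathcal D}\rho^{-|S|}<1$. Then some sequences can be declared \emph{safe} so that the empty sequence is safe, no member of $\mathcal D$ is safe, and for each safe $S$ there are at most $\rho$ elements $x$ for which $Sx$ is not safe.
\end{lemma}

\begin{proof}
Let $\Phi(S)$ be the sum of $\rho^{|S|-|S'|}$ over all $S'\in\mathcal D$ that begin with $S$, and call $S$ safe if $\Phi(S)<1$. The last property holds because $\sum_x\Phi(Sx)\le\rho\Phi(S)$.
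\end{proof}

Two vertices of $H$ are \emph{neighbours} if they lie in a common edge. Given a colouring $\chi$ of $K_N^{(k)}$, two vertices $x,x'\notin Y$ are \emph{twins over $Y$} if $\chi(e\cup\{x\})=\chi(e\cup\{x'\})$ for all $(k-1)$-sets $e\subseteq Y$.

A red \emph{$h$-template} for $H$, with exceptional set $W$, assigns to each $v\in V(H)$ a list $L(v)$ of vertices of $K_N^{(k)}$ such that
\begin{itemize}
\item for $v\in W$, the list $L(v)$ is a single vertex which lies in no other list;
\item for $v\notin W$, we have $|L(v)|\ge h$;
\item if $\{v_1,\dots,v_k\}$ is an edge of $H$ and the vertices $x_i\in L(v_i)$ are distinct, then $\{x_1,\dots,x_k\}$ is red.
\end{itemize}
Its \emph{order} is the size of the union of the lists. The next lemma is the embedding argument of Dragani\'c and Sudakov \cite{DS}, with a template in place of their clique.

\begin{lemma}\label{embed}
Let $H$ be a $k$-graph on $n$ vertices in which every vertex outside $W$ has at most $d$ neighbours, and let $N_0\ge\tau\ge3d\ge3$. Suppose that in a colouring of $K_N^{(k)}$ every set of $N_0$ vertices contains a monochromatic $3d$-template for $H$ of order at most $\tau$. If $N\ge N_0^{(2\tau)^k}n$, then there is a monochromatic copy of $H$.
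\end{lemma}

\begin{proof}
There are at most $Q=3^{(2\tau)^{k-1}}$ classes of twins over a set of at most $2\tau$ vertices. Put $\beta^{-1}=8dQ^2(4N_0)^\tau$ and $\rho=\beta N/(2d)$. The bound on $N$ gives $\beta N\ge4\tau n$.

Let $y=(y_1,\dots,y_\tau)$ be a sequence of distinct vertices, and let $S$ be a sequence of at most $d$ vertices outside $y$. Call $j$ \emph{poor} for $S$ if $y_j$ has fewer than $\beta N$ twins over $S\cup\{y_1,\dots,y_{j-1}\}$. Call $S$ \emph{dangerous} if at least $2d$ indices are poor for it. If $y$ is random and is revealed one vertex at a time, each index is poor with conditional probability at most $2Q\beta$. Hence the sum $f(y)$ of $\rho^{-|S|}$ over all dangerous $S$ has expectation at most
\[(d+1)(N/\rho)^d\,2^\tau(2Q\beta)^{2d}=(d+1)2^\tau(8dQ^2\beta)^d<N_0^{-\tau}.\]
It follows that some set of $N_0$ vertices contains only sequences $y$ with $f(y)<1$. Take a template in this set, say red. Let $y$ contain all of its vertices, beginning with the lists of $W$, and apply Lemma \ref{safe} to the dangerous sequences.

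Map each vertex of $W$ to the vertex in its list. We embed the others in rounds $j=\tau,\tau-1,\dots,|W|+1$. For an unembedded vertex $v$, let $S(v)$ be the sequence of images of its embedded neighbours outside $W$. Call $v$ active in round $j$ if $y_j\in L(v)$ and $j$ is not poor for $S(v)$. Choose a maximal set of active vertices containing no two neighbours. Map each of its members $v$ in turn to an unused twin of $y_j$ over $S(v)\cup\{y_1,\dots,y_{j-1}\}$, avoiding $y$ and keeping all the sequences $S(u)$ safe. This is possible because $n+\tau+d\rho<\beta N$.

A vertex $v$ which is never embedded is active in at most $d$ rounds, since a new neighbour is embedded in each of them. So at least $2d$ indices are poor for its final sequence $S(v)$, which contradicts safety.

Finally, let $e$ be an edge whose vertices outside $W$ are embedded in rounds $j_1>j_2>\cdots$. The set formed by $y_{j_1},y_{j_2},\dots$ and the images of $e\cap W$ is red. Replace $y_{j_1},y_{j_2},\dots$ by the corresponding images, in this order. Each replacement is by a twin over the other $k-1$ vertices, so the image of $e$ is red.
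\end{proof}

We now describe the structure in which we will find templates for $3$-graphs. Put
\[s=\lceil3\sqrt\Delta\,\rceil,\qquad \ell=31s.\]
Consider disjoint vertex sets $U_1,\dots,U_\ell$, called \emph{parts}, each divided into an ordered sequence of at most $M$ \emph{blocks} of size at most $M$. For $i<j$, a vertex $x\in U_i$ \emph{sees} a block $B$ of $U_j$ if $xuu'$ is red whenever $u\in B$ and $u'$ lies in a later block of $U_j$. A \emph{thread} is a sequence $y\in U_1\times\dots\times U_\ell$ in which $y_i$ sees the block of $y_j$ for all $i<j$. The parts form a red \emph{$(M,\epsilon)$-system} if
\begin{enumerate}
\item[(a)] every triple meeting three parts is red;
\item[(b)] every triple with two vertices in different blocks of one part and the third in a later part is red;
\item[(c)] there are at least $\epsilon M^{2\ell}$ threads.
\end{enumerate}

\begin{lemma}\label{template}
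If $0<\epsilon\le1$ and $M\ge\Delta^3\epsilon^{-1/s}$, then every red $(M,\epsilon)$-system contains a red $\Delta$-template for every $\Delta$-bounded $3$-graph $H$.
\end{lemma}

\begin{proof}
Put $\beta=\epsilon^{1/s}/\Delta$ and $\rho=\beta M/(8\Delta)$, so that $\beta M\ge\Delta^2$. Given a thread $y$ and a sequence $S$ of blocks, let $A_j(S)$ be the set of $x\in U_j$ such that $y_1,\dots,y_{j-1}$ see the block of $x$, and $x$ sees every block of $S$ that lies in a later part. Call $j$ \emph{poor} for $S$ if $|A_j(S)|<\beta M^2$. Call $S$ \emph{dangerous} if $|S|\le4s$, at least $12s$ indices are poor for $S$, and each block of $S$ is seen by all the $y_i$ from earlier parts.

The last condition implies that $y_j\in A_j(S)$ for every $j$. Since $A_j(S)$ depends on $y$ only through $y_1,\dots,y_{j-1}$, a fixed $S$ is dangerous for at most $2^\ell\beta^{12s}M^{2\ell}$ threads. For a random thread, the sum of $\rho^{-|S|}$ over dangerous $S$ therefore has expectation at most
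\[(4s+1)(\ell M/\rho)^{4s}\,2^\ell\beta^{12s}\epsilon^{-1}\le(4s+1)2^\ell(8\ell/\Delta)^{4s}<1.\]
Fix a thread $y$ for which this sum is less than $1$, and apply Lemma \ref{safe}.

Give the vertices of $W$ the lists $\{y_1\},\dots,\{y_{|W|}\}$, noting that $|W|\le s$. Let $F$ be the graph on $V(H)\setminus W$ which joins neighbours in $H$. It has maximum degree at most $2\Delta$, and all distances below are taken in $F$. Partition $V(F)$ into at most $5\Delta^2$ classes so that vertices in the same class are at distance at least $3$, and order $V(F)$ class by class.

\medskip\noindent\emph{The procedure.} We place the vertices of $F$ into parts in rounds $j=\ell,\ell-1,\dots,s+1$, using $U_j$ in round $j$. The rounds are divided into two phases of $15s$ rounds. If $uu'w$ is an edge of $H-W$, and $u,u'$ are placed in the same round while $w$ is unplaced, then $u$ and $u'$ are \emph{charged} to $w$. Let $S(w)$ be the sequence of blocks assigned so far to the vertices charged to $w$.

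At the start of each phase, every unplaced vertex $v$ receives a number $\omega(v)\in[s]$. Round $j$ consists of two sweeps through $V(F)$ in the fixed order.

In the first sweep, the round is \emph{open} for an unplaced vertex $v$ if $j$ is not poor for $S(v)$ and no edge containing $v$ has had both its other vertices placed in this round. In its $\omega(v)$-th open round of the phase, $v$ \emph{fires}. It is then placed in $U_j$, unless this would raise the number of vertices charged to some $w$ during this phase above $2s$. In that case we call $w$ \emph{overloaded}, and $v$ remains unplaced for the rest of the phase.

In the second sweep, each vertex $v$ placed in this round is assigned the first block $B$ of $U_j$ such that $|B\cap A_j(S(v))|\ge\beta M/2$, no neighbour of $v$ has been assigned $B$, and all the sequences $S(w)$ remain safe. At least $\beta M/2$ blocks satisfy the first condition, and the other two exclude at most $2\Delta+2\Delta\rho<\beta M/2$. We set $L(v)=B\cap A_j(S(v))$, which has at least $\Delta$ vertices.

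Suppose that every vertex is placed. We check that the lists form a red template. No edge has all three vertices in one part, and edges meeting three parts are covered by (a). Let $uu'w$ be an edge with $u,u'$ in the same part, and so in different blocks. If $w$ is in a later part, we use (b). If $w$ is in an earlier part, then every vertex of $L(w)$ sees the blocks of $u$ and $u'$. Indeed, either $w\in W$, or both blocks occur in $S(w)$.

\medskip\noindent\emph{Choosing the numbers $\omega(v)$.} Each sequence $S(v)$ is safe, has length at most $4s$, and consists of blocks seen by all the $y_i$ from earlier parts. Hence fewer than $12s$ rounds are closed to $v$ because they are poor. Every other closed round charges two new vertices to $v$, so there are at most $s$ of these in a phase. It follows that every vertex which begins a phase unplaced fires during it. If it is still unplaced at the end of the phase, it has an overloaded neighbour.

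\begin{claim}\label{load}
In either phase, let the numbers $\omega(v)$ be independent and uniform. If $w_1,\dots,w_p$ are at pairwise distance at least $3$, then the probability that all of them are overloaded is at most $2^{-sp}$.
\end{claim}

\begin{proof}
If $w$ is overloaded, then the pairs $uu'$ such that $uu'w$ is an edge and $u,u'$ fire in the same round cover more than $2s$ vertices. These pairs therefore contain a forest with $s$ edges. There are at most $\binom\Delta s^p$ choices of such forests for $w_1,\dots,w_p$, and forests for different $w_i$ are vertex-disjoint.

Fix a choice and root each tree at its first vertex. Condition on all the numbers except those of the $sp$ non-root vertices of the forests. We show that at most one assignment of these remaining numbers makes every vertex fire in the same round as its root. Given two such assignments, consider the first step at which the two runs differ. At this step some non-root vertex $v$ fires in just one run. In that run its root has already fired in the current round. The same is then true in the other run, so $v$ must fire there too, a contradiction. The runs are thus identical, and a run determines $\omega(v)$ for every $v$ that fires.

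The required probability is therefore at most $\big(\binom\Delta s s^{-s}\big)^p\le(e\Delta/s^2)^{sp}\le2^{-sp}$.
\end{proof}

We finish with a two-phase argument in the manner of Beck \cite{Beck}. Each step at a vertex $v$ changes only the status of $v$, that is, its count of open rounds, its part and its block. The step depends only on $\omega(v)$ and on the status of vertices within distance $2$. The first phase has $30s$ sweeps, each through at most $5\Delta^2$ classes. So whether $v$ is \emph{left over} from this phase depends only on the numbers within distance $300s\Delta^2\le p$ of $v$, where $p=\Delta^3$.

Let $F^5$ join the vertices at distance at most $5$. Let $E_v$ be the event that there is a set of $p$ left-over vertices which contains $v$, is connected in $F^5$, and has pairwise distances at least $5$. There are at most $(e(2\Delta)^6)^p$ candidates for this set. Overloaded neighbours of its members are at pairwise distance at least $3$, so Claim \ref{load} gives
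\[\mathbb P(E_v)\le\big(e(2\Delta)^72^{-s}\big)^p.\]
The event $E_v$ depends only on the numbers within distance $6p$ of $v$, so it is mutually independent of all but at most $(2\Delta)^{12p+1}$ of the other events. By the Lov\'asz local lemma (see \cite{AS}), we can choose the numbers for the first phase so that no $E_v$ occurs.

Every component of the subgraph of $F$ induced by the left-over vertices now has at most $p(2\Delta)^5$ vertices. Indeed, take a maximal subset of the component which is connected in $F^5$ and has pairwise distances at least $5$. It has fewer than $p$ vertices, and by maximality the whole component lies within distance $4$ of it.

In the second phase, a step at $v$ consults only the neighbours of $v$ and the neighbours of its unplaced neighbours. Different components therefore do not affect one another. Since $p(2\Delta)^52^{-s}<1$, Claim \ref{load} lets us choose the numbers in each component so that none of its vertices is overloaded. Then every vertex is placed.
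\end{proof}

\section{Finding a monochromatic system}

Let $T$ be the power of two with $2\Delta\le T<4\Delta$. Put $\Lambda=\ell$ when there are two colours, and $\Lambda=\ell\log\ell$ when there are three.

\begin{theorem}\label{system}
There is an absolute constant $c_0$ such that the following holds for $q\in\{2,3\}$ and every integer $M\ge2^{c_0\Lambda}$. Every $q$-colouring of the triples of a set of $2^{M^{24}}$ vertices contains a monochromatic $K_T^{(3)}$ or a monochromatic $(M,2^{-c_0\ell\Lambda})$-system.
\end{theorem}

We begin with a lemma on graphs. A colouring of the pairs of $C_1\cup\dots\cup C_\kappa$ is \emph{layered} if, for all $i<j$, each vertex of $C_i$ is joined to all of $C_j$ in a single colour. This colour may depend on the vertex.

\begin{lemma}\label{layer}
There is $\kappa=2^{O(\Lambda)}$ such that every layered $q$-colouring with $\kappa$ classes of size $\kappa$ contains a monochromatic $K_T$.
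\end{lemma}

\begin{proof}
Consider a layered colouring with $R$ classes and no monochromatic $K_T$. Call a colour \emph{$a$-rich} if every subset containing at least an $R^{-4}$ fraction of a class contains a $K_a$ of that colour. Choose a random vertex from each class. We first show the following.
\begin{quote}
$(*)$ If a colour is $a$-rich and $b\ge2T/a$, then the chosen vertices contain a $K_b$ of that colour with probability at most $R^{-b}$.
\end{quote}
Fix a set $I$ of $b$ classes. Let $f_i$ be the fraction of the $i$th of them that is joined in this colour to all later classes of $I$. If at least $b/2$ of the $f_i$ are at least $R^{-4}$, then copies of $K_a$ in the corresponding subsets combine to give a $K_T$. So the vertices chosen from $I$ form a clique of this colour with probability $\prod f_i\le R^{-2b}$. Summing over $I$ proves $(*)$.

Suppose that $q=2$. For $a=2,4,8,\dots,T$, put $R_a=\binom{2a+4T/a}{2a}$ and $n_a=R_a^5n_{a/2}$, where $n_1=1$. We prove by induction that a layered colouring with $n_a$ classes of size $n_a$ contains a monochromatic $K_T$ or has a red $K_a$ inside some class. This is trivial for $a=1$. Suppose that it fails for some $a\ge2$. By induction, fewer than $n_{a/2}$ classes have a subset of size $n_{a/2}$ with no red $K_{a/2}$. Keep $R=R_a$ of the other classes. Then red is $(a/2)$-rich. Blue is $(T/a)$-rich by the Erd\H{o}s--Szekeres bound, since no class contains a red $K_a$. By the same bound, any $R$ vertices contain a red $K_{4T/a}$ or a blue $K_{2a}$. This contradicts $(*)$.

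We may therefore take $\kappa=n_T$. Writing $\min(2a,4T/a)=\mu_a\sqrt{8T}$, we have $\log R_a\le\sqrt{8T}\,\mu_a\log(2e/\mu_a^2)$. The numbers $\mu_a\le1$ form two geometric progressions, so $\log\kappa=O(\sqrt T)$.

Suppose that $q=3$. Put $a=\lceil\sqrt T\rceil$, $R=(5T)^{4a}$ and $\kappa=R^9$, and assume that there is no monochromatic $K_T$. By the Erd\H{o}s--Szekeres bound, any $R$ vertices contain a $K_{2a}$ in one of any two prescribed colours. If some colour is not $a$-rich in a given class, pass to a subset of size $R^5$ with no $K_a$ in that colour. The other two colours are then $a$-rich in this subset. We thus find $R$ classes in which the same two colours are $a$-rich, which contradicts $(*)$ with $b=2a$.
\end{proof}

For the rest of this section, $\chi$ is a $q$-colouring of triples with no monochromatic $K_T^{(3)}$. We put $\sigma=M^4$ and
\[\gamma=\begin{cases}4^{-2\ell-2}&\text{if }q=2,\\(4T)^{-4\ell}&\text{if }q=3,\end{cases}\qquad\qquad \delta=\Big(\frac{\gamma}{2\kappa}\Big)^5.\]
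Both $\gamma$ and $\delta$ are $2^{-O(\Lambda)}$. By taking $c_0$ large, we may assume that $\gamma M\ge2\kappa$ and $(\delta\gamma)^2\ge M^{-1/2}$.

A \emph{chain over $X$} is a sequence of disjoint blocks $B_1,B_2,\dots$ of size $M$, disjoint from $X$, together with functions $\lambda_i$ on $X\cup B_1\cup\dots\cup B_{i-1}$, such that $\chi(xyz)=\lambda_i(x)$ whenever $x$ is in the domain of $\lambda_i$, $y\in B_i$, and $z$ lies in a later block. This is the construction of Erd\H{o}s and Rado with blocks in place of vertices (compare \cite{CFS2}).

\begin{lemma}\label{chain}
Let $X$ and $Z$ be disjoint sets with $|X|+M^2\le\sigma$.
\begin{enumerate}
\item[(i)] If $|Z|\ge2^{\sigma^2}$, then $Z$ contains a chain of $M$ blocks over $X$.
\item[(ii)] If $p\ge2^{\sigma^2}$ and $|Z|\ge p^{2\sigma}$, then there is a set $P\subseteq Z$ of size $p$ with the following property. For every $Y\subseteq P$ with $|X\cup Y|\le\sigma$, each $z\in P\setminus Y$ has at least $|Z|p^{-2\sigma}$ twins over $X\cup Y$ in $Z$.
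\end{enumerate}
\end{lemma}

\begin{proof}
(i) Colour each pair $yz$ in $Z$ by the function $x\mapsto\chi(xyz)$ on $X$. This uses at most $Q=3^\sigma$ colours. Fix $QM$ vertices of $Z$. Every other vertex is joined to some $M$ of them in a single colour. Hence there are a block $B_1$ and a set $Z'$, joined completely in one colour $\lambda_1$, with
\[|Z'|\ge\frac{|Z|-QM}{Q(eQ)^M}\ge2^{-2\sigma M}|Z|.\]
Repeat with $X\cup B_1$ and $Z'$, for $M$ steps in all.

(ii) For a fixed $Y$ there are at most $3^{\binom\sigma2}\le p$ classes of twins, so at most $|Z|p^{1-2\sigma}$ vertices $z$ have too few twins. A random $p$-subset of $Z$ thus contains on average at most $(\sigma+1)p^{2-\sigma}<1$ offending pairs $(Y,z)$.
\end{proof}

The next lemma is the heart of the proof. A \emph{line} of an array is a row or a column, with its natural order.

\begin{lemma}\label{grid}
Let $X$ and $Z$ be disjoint, with $|X|+M^3\le\sigma$ and $|Z|\ge2^{2\sigma^5}$. There is a random object, called a \emph{grid}, which consists of disjoint sets $V,Z'\subseteq Z$ with $|Z'|\ge2^{-2\sigma^5}|Z|$ and the following data. With probability at most $2/3$ the grid is \emph{void}, and then $V=\emptyset$. Otherwise there is a function $\alpha$ on $X$, and $V$ is divided into blocks of size $M$ which occupy distinct cells of an $M\times M$ array. For each block $B$ and each of the two lines $J$ through it, there are a function $\lambda_{B,J}$ on $X$ and a colour $\psi_{B,J}$. These satisfy the following.
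\begin{enumerate}
\item[(G1)] $\chi(xuw)=\alpha(x)$ for all $x\in X$, $u\in V$ and $w\in Z'$.
\item[(G2)] If $u\in B$ and $u'$ lies in a later block of $J$, then $\chi(xuu')=\lambda_{B,J}(x)$ for all $x\in X$, and $\chi(uu'w)=\psi_{B,J}$ for all $w\in Z'$.
\item[(G3)] Let $\mathcal S$ be any set of functions on $X$. Call $B$ \emph{$\mathcal S$-good} if $\alpha$ and both functions $\lambda_{B,J}$ lie in $\mathcal S$, and the two colours $\psi_{B,J}$ are different. The expected number of $\mathcal S$-good blocks is at least $\delta\,(\mathbb P(\alpha\in\mathcal S)-\gamma)M^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $P\subseteq Z$ from Lemma \ref{chain}(ii) with $p=2^{\sigma^4}$. Starting from $X_1=X$ and $Z_1=P$, we perform $M$ stages.

At stage $j$, apply Lemma \ref{chain}(ii) to $X_j$ and $Z_j$ with $p=2^{\sigma^2}$. In the resulting set, find a chain $B_{j,1},\dots,B_{j,M}$ over $X_j$, with functions $\lambda_{j,i}$. Fix a vertex $z_{j,i}$ in each block. Now choose $c_j\in[M]$ uniformly at random. Let $X_{j+1}$ consist of $X_j$ and the blocks $B_{j,i}$ with $i\ne c_j$, and let $Z_{j+1}$ be the set of twins of $z_{j,c_j}$ over $X_{j+1}$ in $Z_j$. Since $|Z_{j+1}|\ge2^{-2\sigma^3}|Z_j|$, all $M$ stages can be carried out.

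Call $B_{j,i}$ \emph{early} if $i<c_j$ and \emph{late} if $i>c_j$. For $y\in B_{j,i}$ and $w\in Z_{j+1}$, replacing $w$ by its twin $z_{j,c_j}$ gives
\begin{align}
\chi(xyw)&=\lambda_{j,i}(x)&&\text{if $B_{j,i}$ is early and $x$ is in the domain of $\lambda_{j,i}$},\label{early}\\
\chi(xyw)&=\lambda_{j,c_j}(x)&&\text{if $B_{j,i}$ is late and $x\in X_j$}.\label{late}
\end{align}
By (\ref{early}), the early blocks form a chain over $X$ in lexicographic order.

Choose $(j_0,i_0)\in[M]^2$ uniformly at random. If $B_{j_0,i_0}$ is not early, declare the grid void and put $Z'=Z$. This has probability $(M+1)/(2M)\le 2/3$. Otherwise put $z=z_{j_0,i_0}$, and let $\alpha$ be the restriction of $\lambda_{j_0,i_0}$ to $X$. Let $V$ be the union of the late blocks $B_{j,i}$ with $j>j_0$, where $B_{j,i}$ occupies cell $(j,i)$. Let $Z'$ be the set of twins of $z$ over $X\cup V$ in $Z$. It has the required size by the choice of $P$, and (G1) follows from (\ref{early}).

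For $B=B_{j,i}$, consider the function $\lambda_{j,i}$ if $J$ is its row, and $\lambda_{j,c_j}$ if $J$ is its column. Let $\lambda_{B,J}$ be the restriction of this function to $X$, and let $\psi_{B,J}$ be its value at $z\in X_j$. Then (G2) follows from the definition of a chain for rows, and from (\ref{late}) for columns.

It remains to prove (G3). Call $B_{j,i}$ an $\mathcal S$-block if $\lambda_{j,i}$ restricted to $X$ lies in $\mathcal S$. A \emph{split} is a triple $(B_{j',i'},B_{j,h},B_{j,i})$ of $\mathcal S$-blocks such that the first is early, $j'<j$, $h<i$, and
\[\lambda_{j,h}(z_{j',i'})\ne\lambda_{j,i}(z_{j',i'}).\]
The block $B_{j,i}$ belongs to the grid and is $\mathcal S$-good exactly when $(B_{j_0,i_0},B_{j,c_j},B_{j,i})$ is a split. Whether a given triple is a split is decided before $c_j$ is chosen. So the expected number of $\mathcal S$-good blocks is $M^{-3}$ times the expected number of splits.

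The expected number of early $\mathcal S$-blocks is $\mathbb P(\alpha\in\mathcal S)M^2$. With probability at least $\mathbb P(\alpha\in\mathcal S)-\gamma$, there are therefore at least $\gamma M^2$ of them. It suffices to show that in this case there are at least $\delta M^5$ splits.

Put $M'=\lceil\gamma M/2\rceil\ge\kappa$. We can fix $M'$ stages and $M'$ early $\mathcal S$-blocks in each. Select $\kappa$ of these stages at random, and $\kappa$ of the fixed blocks in each at random. For selected blocks $B_{j',i'}$ preceding $B_{j,i}$, give the pair $z_{j',i'}z_{j,i}$ the colour $\lambda_{j,i}(z_{j',i'})$. As the early blocks form a chain, a monochromatic $K_T$ in this graph would span a monochromatic $K_T^{(3)}$. By Lemma \ref{layer} the colouring is not layered, so the selected blocks always contain a split. A given split is selected with probability at most $(\kappa/M')^5$. Hence there are at least $(M'/\kappa)^5\ge\delta M^5$ splits.
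\end{proof}

\begin{proof}[Proof of Theorem \ref{system}]
Apply Lemma \ref{grid} $M$ times to obtain grids with vertex sets $V_1,\dots,V_M$ and functions $\alpha_1,\dots,\alpha_M$. For the $g$th grid we take $X=V_1\cup\dots\cup V_{g-1}$, and we take $Z$ to be the set $Z'$ from the previous grid. The initial $2^{\sigma^6}$ vertices are enough for this.

A \emph{history} is a sequence $(u_1,a_1),\dots,(u_h,a_h)$ with $0\le h\le3T$, where the $a_i$ are colours, $u_i\in V_{g_i}$, and $0=g_0<g_1<\dots<g_h$. For a grid $g>g_h$, let $\mathcal S$ be the set of functions that take the value $a_i$ at $u_i$ for every $i$. The grid is \emph{available} for the history if it is not void and $\alpha_g\in\mathcal S$. The vertices of its $\mathcal S$-good blocks are \emph{successors} of the history.

\begin{claim}\label{conc}
With positive probability, at least $M/4$ grids are not void and, for every history with at least $3\gamma M$ available grids, the first $\lceil3\gamma M\rceil$ of these contain at least $\delta\gamma M^4$ successors.
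\end{claim}

\begin{proof}
Specify a history by its colours and by the positions of its vertices within the grids. There are at most $(3M^4)^{3T+1}$ possibilities. Fix one. For $g>g_h$, let $I_g$ indicate that grid $g$ is available, and let $Y_gM^3$ be the number of successors in it. By (G3), the variable $Y_g-\delta(I_g-\gamma)$ has nonnegative expectation conditional on the earlier grids. It takes values in an interval of length $2$. By the Azuma--Hoeffding inequality, its sum over a given interval $g_h<g\le g'$ is less than $-\delta\gamma M$ with probability at most $e^{-(\delta\gamma)^2M/2}\le e^{-\sqrt M/2}$.

Since $T\le(\log M)^2$, with probability close to $1$ this happens for no history and no $g'$. In that case $\sum I_g\ge3\gamma M$ implies $\sum Y_g\ge\delta\gamma M$, as required. The statement about void grids follows from the same inequality.
\end{proof}

Fix grids as in the claim. We grow histories from the empty one. At each step, the \emph{candidates} are the successors in the first $\lceil3\gamma M\rceil\le4\gamma M$ available grids, and the other available grids are \emph{remaining}. A \emph{free step} appends a pair $(u,a)$, where $u$ is an arbitrary candidate and $a$ is one of the two colours $\psi_{B,J}$ of its block. We show that $q\ell$ free steps can always be made.

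If $q=2$, let $a$ be the more common value of $\alpha_g(u)$ among the remaining grids. Both colours occur as $\psi_{B,J}$, so this is a free step. By induction, at least $4^{-h-1}M$ grids are available after $h\le 2\ell$ steps, and this is at least $16\gamma M$ for $h<2\ell$.

If $q=3$, we also use \emph{forced steps}. Suppose that for some candidate $u$ and some colour $a$ we have $\alpha_g(u)=a$ for at least a $1-1/T$ fraction of the remaining grids. Then we append the first such pair $(u,a)$ in some fixed order. Otherwise, for each candidate $u$, two colours each occur as $\alpha_g(u)$ for at least a $1/(2T)$ fraction of the remaining grids. One of them is among the two colours $\psi_{B,J}$, and we use it for a free step. By (G1), entries of the same colour span a monochromatic clique, so the history always has length less than $3T$. As long as at least $4\gamma MT$ grids are available, a forced step retains at least a $(1-1/T)^2$ fraction of them and a free step at least a $1/(4T)$ fraction. So until the last free step at least $4^{-7}(4T)^{-3\ell}M\ge4\gamma MT$ grids are available.

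In both cases, there are at least $(\delta\gamma M^4)^{q\ell}$ distinct sequences of $q\ell$ vertices chosen at the free steps. Each contains $\ell$ entries of the same colour. There are at most $q2^{q\ell}$ choices for this colour and the positions of the entries, and the grids have at most $M^4$ vertices in all. Hence for some colour, say red, we obtain at least $(\delta\gamma/4)^{q\ell}M^{4\ell}$ distinct subsequences $(y_1,\dots,y_\ell)$.

For each of these and each $i$, choose the line $J_i$ through the block $B$ of $y_i$ for which $\psi_{B,J_i}$ is red. There are at most $2M^2$ lines in all. So the same lines $J_1,\dots,J_\ell$ are chosen for at least $\epsilon M^{2\ell}$ sequences, where
\[\epsilon=(\delta\gamma/8)^{q\ell}\ge2^{-c_0\ell\Lambda}.\]
Let $U_i$ be the set of vertices which occur as $y_i$ in these sequences, divided into blocks as in $J_i$.

For $i<j$, the function $\alpha$ of the grid containing $J_j$ is red on $U_i$, so (G1) gives (a). Every block $B$ meeting $U_i$ has $\psi_{B,J_i}$ red, so (G2) gives (b). In each sequence, $\lambda_{B,J_j}(y_i)$ is red whenever $i<j$ and $B$ is the block of $y_j$. By (G2) the sequences are threads, which gives (c).
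\end{proof}

\section{The Ramsey theorem}

We use the basic step of Erd\H{o}s and Rado \cite{ER} in the following form. For fixed $j$ and large $m$, every colouring of the $j$-subsets of a set of size $2^{m^j}$ with at most three colours contains a sequence of $m$ vertices in which the colour of a $j$-set is determined by its first $j-1$ vertices.

\begin{proof}[Proof of Theorems \ref{main} and \ref{three}]
Let $H'$ be the $3$-graph formed by all triples contained in edges of $H$. It is $\Delta'$-bounded with the same exceptional set, where $\Delta'=k^2\Delta$. Define $s,\ell,T$ and $\Lambda$ using $\Delta'$. Then $\Lambda=O(\sqrt\Delta)$ for two colours and $\Lambda=O(\sqrt\Delta\log\Delta)$ for three, with constants depending on $k$. Put
\[M=\lceil\Delta'^3\,2^{31c_0\Lambda}\rceil=2^{O(\Lambda)},\qquad N_1=2^{M^{24}},\qquad\tau=\ell M^2.\]
By Theorem \ref{system}, every $q$-colouring of the triples of $N_1$ vertices contains a monochromatic $K_T^{(3)}$ or a monochromatic system to which Lemma \ref{template} applies. In either case it contains a monochromatic $\Delta'$-template for $H'$ of order at most $\tau$. For the clique this holds because $T\ge\Delta'+|W|$.

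Apply the Erd\H{o}s--Rado step $k-3$ times. We obtain a number $N_0=t_{k-2}(N_1^{O(1)})=t_k(O(\Lambda))$ such that every $q$-colouring of $K_{N_0}^{(k)}$ contains a sequence of $N_1$ vertices in which the colour of a $k$-set is determined by its first three vertices. This defines a colouring of the triples of the sequence, where triples that begin no $k$-set are coloured arbitrarily. A monochromatic template for $H'$ in this colouring is also one for $H$ in the original colouring.

Each vertex of $H$ outside $W$ has at most $d=(k-1)\Delta$ neighbours, and $3d\le\Delta'$. Lemma \ref{embed} now gives
\[r(H;q)\le N_0^{(2\tau)^k}n=t_k(O(\Lambda))\,n.\qedhere\]
\end{proof}

\section{Lower bound construction}

We show that the square root in Theorem \ref{main} is the natural limit for every $k$. The colouring is the stepping-up colouring of Erd\H{o}s and Hajnal. The idea of applying it to hypergraphs built from expanders is due to Brada\v{c}, Fox and Sudakov \cite{BFS}; see also \cite{BHS,FL}.

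\begin{theorem}\label{lower}
For every $k\ge3$ and all large $n$, there is a $k$-graph $H$ with $n$ vertices and maximum degree $O(n^2)$ such that
\[r(H)>t_{k-2}\big(r(K_b^{(3)})-1\big),\qquad\text{where }b=\lceil10^{-k}n\rceil.\]
\end{theorem}

If the conjecture of Erd\H{o}s, Hajnal and Rado holds, the right-hand side is $t_k(\Omega(n))$. As $H$ has $O(n^3)$ edges, Theorem \ref{main} and Corollary \ref{edges} are then both sharp.

\begin{proof}
Put $\eta=10^{-k-3}/k$ and $u=\lceil2\eta n\rceil$. Let $G$ be a graph on $n$ vertices, with maximum degree bounded in terms of $k$, in which any two disjoint sets of size at least $\eta n$ are joined by an edge. A random regular graph of large constant degree has this property. Given any sequence of disjoint sets of size at least $u$, there is a path in $G$ with one vertex in each. Indeed, by induction, at least $\eta n$ vertices of each set end such a path through the earlier sets.

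For $A\subseteq V(G)$, let $H_j[A]$ be the $j$-graph whose edges are the $j$-subsets of $A$ inducing at most three components in $G$. We take $H=H_k[V(G)]$, which has maximum degree $O(n^2)$. Note that $H_3[A]$ is complete.

Let $\chi_3$ be a two-colouring of the triples of $N_3=r(K_b^{(3)})-1$ vertices with no monochromatic $K_b^{(3)}$. For $j\ge4$, we define $\chi_j$ on the $N_j=2^{N_{j-1}}$ binary strings of length $N_{j-1}$, ordered as integers. Let $\delta(x,y)$ be the most significant position in which $x$ and $y$ differ. Given $x_1<\dots<x_j$, put $\delta_i=\delta(x_i,x_{i+1})$. If this sequence is strictly monotone, use the colour $\chi_{j-1}(\{\delta_1,\dots,\delta_{j-1}\})$. Otherwise use blue if $\delta_1>\delta_2<\delta_3$, and red in all other cases.

Suppose that $\chi_j$ contains a monochromatic copy of $H_j[A]$ with $|A|\ge100ku$. We show that $\chi_{j-1}$ contains a monochromatic copy of $H_{j-1}[A']$ for some $A'$ with $|A'|\ge|A|/10$. Iterating from $j=k$ then gives a monochromatic $K_b^{(3)}$ in $\chi_3$, a contradiction.

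Identify $A$ with its image, and obtain $A_0$ by removing the $ku$ largest elements. Suppose we are given two vertices of $A_0$ and two disjoint subsets of $A_0$ of size at least $u$ which avoid them. Then there is an edge of $H_j[A]$ whose first four vertices are the two given vertices and one vertex from each subset. To find it, take a path through the two subsets and through $j-4$ disjoint $u$-sets of removed elements.

Split $A_{i-1}$ according to the most significant position $d_i$ in which its elements are not all equal. Let $A_i$ be the larger piece and $D_i$ the other. Stop on reaching a set $Z$ with $2u\le|Z|<4u$. Then $d_1>d_2>\cdots$, and each $D_i$ lies entirely on one side of $A_i$.

Suppose that the copy is blue. Two vertices of $D_i$ and two of $Z$ give $\delta_1<\delta_2>\delta_3$, so every $D_i$ is a singleton.

Suppose that the copy is red. Two vertices of $Z$, together with a vertex on each side of $Z$, give $\delta_1>\delta_2<\delta_3$. So all the $D_i$ lie on the same side. Let $p$ be least with $|D_1\cup\dots\cup D_p|\ge u$. For $i>p$, a vertex of this union, two vertices of $D_i$ and a vertex of $Z$ give the same pattern. So $D_i$ is a singleton for all $i>p$.

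In both cases there are at least $(|A_0|-u)/2-4u\ge0.4|A|$ singletons $D_i$. At least half of them lie on the same side of $Z$, and all but at most $u$ of those have a $G$-neighbour in $Z$. Let $A'$ be the set of these, so that $|A'|\ge|A|/10$. Every edge of $H_{j-1}[A']$ extends to an edge of $H_j[A]$ by adding a $G$-neighbour in $Z$. The sequence of $\delta$'s of the extended edge is monotone and consists of the corresponding positions $d_i$. Mapping the vertex of $D_i$ to $d_i$ therefore gives the required monochromatic copy.
\end{proof}

\section{Conclusion}

We have not proved that Theorem \ref{main} is sharp unconditionally. For $k=3$, a matching lower bound would prove the conjecture of Erd\H{o}s, Hajnal and Rado, because of the bound in terms of clique Ramsey numbers in \cite{DS}. Conversely, by Theorem \ref{lower}, replacing $c\sqrt\Delta$ with $o(\sqrt\Delta)$ for even one $k$ would disprove that conjecture. It would be interesting to have a comparison with cliques which is sharp whatever their Ramsey numbers turn out to be.

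\begin{problem}
Is there a constant $C$ such that every $3$-graph $H$ with $n$ vertices and maximum degree $\Delta$ satisfies $r(H)\le r\big(K^{(3)}_{\lceil C\sqrt\Delta\rceil}\big)^C\,n$?
\end{problem}

With three colours, the two colours offered by a good block may both be rare among the later grids. This is the main source of the logarithm in Theorem \ref{three}.

\begin{problem}
Can the factor $\log\Delta$ be removed from Theorem \ref{three}?
\end{problem}

\begin{thebibliography}{99}
\small
\bibitem{AS} N. Alon and J. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.
\bibitem{Beck} J. Beck, An algorithmic approach to the Lov\'asz local lemma I, \emph{Random Structures Algorithms} 2 (1991).
\bibitem{BFS} D. Brada\v{c}, J. Fox and B. Sudakov, Ramsey numbers of hypergraphs of a given size, arXiv:2308.10833.
\bibitem{BHS} D. Brada\v{c}, Z. Hunter and B. Sudakov, Lower bounds for Ramsey numbers of bounded degree hypergraphs, arXiv:2502.20863.
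\bibitem{CRST} V. Chv\'atal, V. R\"odl, E. Szemer\'edi and W. T. Trotter, The Ramsey number of a graph with bounded maximum degree, \emph{J. Combin. Theory Ser. B} 34 (1983).
\bibitem{Con} D. Conlon, Hypergraph packing and sparse bipartite Ramsey numbers, \emph{Combin. Probab. Comput.} 18 (2009).
\bibitem{CFR} D. Conlon, J. Fox and V. R\"odl, Hedgehogs are not colour blind, arXiv:1511.00563.
\bibitem{CFS} D. Conlon, J. Fox and B. Sudakov, Ramsey numbers of sparse hypergraphs, \emph{Random Structures Algorithms} 35 (2009); arXiv:0710.0027.
\bibitem{CFS2} D. Conlon, J. Fox and B. Sudakov, Large almost monochromatic subsets in hypergraphs, \emph{Israel J. Math.} 181 (2011).
\bibitem{CFKO} O. Cooley, N. Fountoulakis, D. K\"uhn and D. Osthus, Embeddings and Ramsey numbers of sparse $k$-uniform hypergraphs, \emph{Combinatorica} 29 (2009).
\bibitem{DS} N. Dragani\'c and B. Sudakov, Ramsey numbers of sparse graphs: the power of many cliques, arXiv:2612.02430.
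\bibitem{EHR} P. Erd\H{o}s, A. Hajnal and R. Rado, Partition relations for cardinal numbers, \emph{Acta Math. Acad. Sci. Hungar.} 16 (1965).
\bibitem{ER} P. Erd\H{o}s and R. Rado, Combinatorial theorems on classifications of subsets of a given set, \emph{Proc. London Math. Soc.} (3) 2 (1952).
\bibitem{FL} C. Fan and Q. Lin, Two-color Ramsey lower bounds for bounded degree hypergraphs, arXiv:2603.24627.
\bibitem{FS} J. Fox and B. Sudakov, Density theorems for bipartite graphs and related Ramsey-type results, \emph{Combinatorica} 29 (2009).
\bibitem{GRR} R. L. Graham, V. R\"odl and A. Ruci\'nski, On graphs with linear Ramsey numbers, \emph{J. Graph Theory} 35 (2000).
\bibitem{GRS} R. L. Graham, B. L. Rothschild and J. H. Spencer, \emph{Ramsey Theory}, 2nd ed., Wiley, 1990.
\bibitem{KR} A. V. Kostochka and V. R\"odl, On Ramsey numbers of uniform hypergraphs with given maximum degree, \emph{J. Combin. Theory Ser. A} 113 (2006).
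\bibitem{NORS} B. Nagle, S. Olsen, V. R\"odl and M. Schacht, On the Ramsey number of sparse 3-graphs, \emph{Graphs Combin.} 24 (2008).
\end{thebibliography}

\end{document}
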